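\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\N}{\mathbb N}
\newcommand{\Ex}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\C}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}
\title{Isometric Proximity to $\ell_p$ in Hereditarily Indecomposable Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $1<p<\infty$ we construct a reflexive Banach space $X$ with a basis such that every asymptotic model of $X$ is isometrically the unit vector basis of $\ell_p$, although $X$ contains no unconditional basic sequence. This answers a question of Halbeisen and Odell on spaces with $1$-unconditional asymptotic models. In fact, every operator from a subspace of $X$ into a quotient of $X$ is a compact perturbation of a multiple of the canonical map. Thus all quotients of subspaces of $X$ have the scalar-plus-compact property. The construction uses a strengthened form of the Odell--Schlumprecht distortion of the sphere of $\ell_1$.
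\end{abstract}

\section{Introduction}

Since Tsirelson's example \cite{Ts} it has been known that a Banach space can resemble $\ell_1$ far along its basis without containing $\ell_1$. Argyros and Deliyanni \cite{AD} showed that such a space may even be hereditarily indecomposable, and Deliyanni and Manoussakis \cite{DM} did the same for $\ell_p$. In all these examples the resemblance holds only up to a constant.

If no constant is lost, there are strong positive results. Odell, Tomczak-Jaegermann and Wagner \cite{OTW} measured proximity to $\ell_1$ by a transfinite sequence of stabilized constants. They proved that the space contains $\ell_1$ as soon as the first of these equals one \cite[Proposition 4.11]{OTW}. A space whose two-dimensional asymptotic structure is isometrically unique contains $c_0$ or some $\ell_p$ \cite{MMT}. For $\ell_1$ and $c_0$, Odell and Schlumprecht \cite{OS2} needed the isometric hypothesis only for spreading models, and they asked about $\ell_p$.

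A spreading model records the limiting norms of combinations of widely separated terms of one sequence. An asymptotic model, introduced by Halbeisen and Odell \cite{HO}, allows each term to come from a different sequence. The problem list of \cite{HO} repeats the question about $\ell_p$ for asymptotic models. It also asks for a much weaker conclusion: if all asymptotic models of a space are $1$-unconditional, must it contain an unconditional basic sequence, or an asymptotically unconditional one?

The closest earlier constructions are those of Argyros and Motakis \cite{AM}, Argyros, Georgiou and Motakis \cite{AGM}, and Argyros, Georgiou, Manoussakis and Motakis \cite{AGMM}. They give spaces whose spreading models, or asymptotic models, are uniformly equivalent to the basis of $\ell_p$ and which have no asymptotic $\ell_p$ subspace. An example of Baudier, Lancien, Motakis and Schlumprecht, discussed in \cite{AM}, has isometric $\ell_p$ asymptotic models and is not itself asymptotic $\ell_p$. A positive result under an additional hypothesis was announced by Krause \cite{K}.

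Here we show that for $1<p<\infty$ the isometric hypothesis is compatible with an extreme lack of unconditional structure. We build a reflexive space $X$ in which
\[
 \lim_m\lim_n\|x_m+y_n\|^p=\lim_m\|x_m\|^p+\lim_n\|y_n\|^p
\]
for all weakly null sequences for which the limits exist, and likewise for any finite number of sequences (Theorem \ref{models}). Nevertheless, every operator from a subspace of $X$ into a quotient of $X$ is a multiple of the canonical map plus a compact operator, and no basic sequence in $X$ is even asymptotically unconditional (Theorem \ref{ops}). So all the questions above have negative answers. For $p=2$ the space has exactly the asymptotic models of Hilbert space.

For comparison, the first hereditarily indecomposable space is due to Gowers and Maurey \cite{GM}, and Ferenczi \cite{F} proved that all its quotients of subspaces are indecomposable. The first space with the scalar-plus-compact property is the $\mathcal L_\infty$ space of Argyros and Haydon \cite{AH}.

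\medskip
The paper is arranged as follows. Section 2 fixes notation and states two known results that we use.

Section 3 is about distortion. We construct sets $\D_c$ of probabilities on $\N$ which can be reached by repeated averaging and which are almost mutually singular. The method, entropy maximization in Schlumprecht's space, is that of Odell and Schlumprecht \cite{OS1}; see also Maurey \cite{Ma}. We need the additional feature that any prescribed number of these measures can be separated simultaneously, far enough along the basis (Proposition \ref{sets}).

In Section 4 we define $X$. Its special functionals are coded in the manner of Maurey and Rosenthal \cite{MR} and of \cite{GM}, with the sets $\D_c$ serving as weights. In a lattice one would attach a measure to a functional by multiplying it by a vector which it norms. That is not available here. Instead, each functional carries a formal positive vector, its shadow, and the cost of adding functionals depends on the overlap of their shadows. This device, and the two probabilistic estimates which go with it, are the main new ingredients.

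Section 5 shows that the $\ell_p$ formula for $\|u+y\|$ can fail only if the later vector $y$ is detected by a weight whose code refers to $u$ (Lemma \ref{reduction}). One vector cannot refer to too many predecessors, and this determines the asymptotic models. In Section 6 we choose each vector to refer to its predecessors, and obtain the results on operators.

\section{Preliminaries}

Spaces are real, subspaces are closed and operators are bounded. We fix $1<p<\infty$, let $q$ be the conjugate exponent, and write $a\oplus b=(a^p+b^p)^{1/p}$.

Elements of $c_{00}$ serve both as vectors and as functionals. Their products, powers and order are taken coordinatewise, except that $x<y$ means $\max\supp x<\min\supp y$. For $E\subseteq\N$, $Ex$ is the restriction of $x$ to $E$. We say that $x$ lies \emph{beyond} $t$ if $\supp x\subseteq[t,\infty)$. A \emph{probability} is a nonnegative element of $c_{00}$ with sum one, regarded also as a measure. If $\nu_1<\nu_2<\cdots$ are probabilities and $J$ is finite and nonempty, then $\nu_J=|J|^{-1}\sum_{j\in J}\nu_j$.

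\subsection{Asymptotic models}

\begin{defin}\cite{HO}
A sequence $(v_i)$ is an \emph{asymptotic model} of a space if the space contains normalized basic sequences $(x^i_n)_n$, $i\in\N$, such that for all $k$ and all scalars,
\[
 \Big\|\sum_{i=1}^k a_iv_i\Big\|=\lim_{n_1}\cdots\lim_{n_k}\Big\|\sum_{i=1}^k a_ix^i_{n_i}\Big\| .
\]
Spreading models arise when all the sequences $(x^i_n)_n$ coincide.
\end{defin}

In \cite{HO} the basis constants are also required to be uniformly bounded, which will not matter to us. A basic sequence $(y_k)$ is \emph{asymptotically unconditional} if the block sequences of length $N$ of $(y_k)_{k\ge N}$ are unconditional with a constant independent of $N$. An infinite-dimensional space is \emph{hereditarily indecomposable} if no subspace is a direct sum of two infinite-dimensional subspaces.

\subsection{Two known results}

Let $\Lambda(n)=\log_2(n+1)$. Schlumprecht \cite{S} constructed a $1$-unconditional norm $|\cdot|$ on $c_{00}$ satisfying
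\[
 |v|=\max\Big\{\|v\|_\infty,\ \sup_{n\ge2}\frac{|v|_n}{\Lambda(n)}\Big\},
 \qquad |v|_n=\sup_{E_1<\dots<E_n}\sum_{i=1}^n|E_iv| ,
\]
where the $E_i$ are intervals. Thus $|v|\le|v|_n\le\min\{\|v\|_1,\Lambda(n)|v|\}$. We denote the dual norm of $|\cdot|$ by $|\cdot|^*$.

Rosenthal's inequality \cite{R} says that for $s>1$ there is $C_0=C_0(s)\ge1$ such that independent nonnegative random variables satisfy
\begin{equation}\label{ros}
 \Ex\Big(\sum Z_k\Big)^s\le C_0\Big(\big(\sum\Ex Z_k\big)^s+\sum\Ex Z_k^s\Big).
\end{equation}
All our random variables take finitely many values.

\section{The families $\D_c$}

\begin{defin}
A nonempty class $\C$ of block sequences of rational probabilities is an \emph{averaging class} if it is closed under subsequences and has the following property. Given $(\nu_j)\in\C$ and positive integers $(Q_i)$, there are sets $B_1<B_2<\cdots$ with $|B_i|=Q_i$ such that $(\nu_{J_i})_i\in\C$ whenever $\emptyset\ne J_i\subseteq B_i$.
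\end{defin}

By a \emph{tail} of a measure we mean its restriction to a final interval of $\N$.

\begin{prop}\label{sets}
There are sets $\D_c$, $c\in\N$, of rational probabilities, and for all $c$, $\mu\in\D_c$ and $t\in\N$ there is a tail $\mu^{[t]}$ of $\mu$, with these properties.
\begin{description}
\item[a)] For each $c$, every averaging class contains a sequence all of whose terms belong to $\D_c$.
\item[b)] If $\mu\in\D_c$ then $(\mu-\mu^{[t]})([t,\infty))\le1/c$. If also $c\ge t$, then $\mu^{[t]}=\mu$.
\item[c)] Given $K\in\N$ and $\delta>0$, the following holds for all sufficiently large $t$. Whenever $\mu_k\in\D_{c_k}$ for $k\le K$, there are pairwise disjoint sets $Y_c\subseteq\N$ such that $\mu_k^{[t]}(\N\setminus Y_{c_k})\le\delta$ for all $k$.
\end{description}
\end{prop}

The proof requires three lemmas. Call a probability $\mu$ \emph{$n$-flat} if there are $v,v^*\ge0$, supported in $\supp\mu$, with
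\[
 |v|_n\le1,\qquad |v^*|^*\le1,\qquad \|\mu-vv^*\|_1\le1/n .
\]
The condition becomes stronger as $n$ increases.

\begin{lemma}\label{flat}
For $n,r\in\N$ there is $R=R(n,r)\ge r$ such that for any probabilities $\nu_1<\dots<\nu_R$ there is an interval $J\subseteq[1,R]$ with $|J|\ge r$ and $\nu_J$ $n$-flat.
\end{lemma}

\begin{proof}
For $\nu\ge0$ let
\[
 \Phi(\nu)=\min\Big\{-\sum_i\nu(i)\log w(i): w\ge0,\ |w|^*\le1\Big\},
\]
and define $\Phi_n$ in the same way using the dual ball of $|\cdot|_n$. Both are positively homogeneous, and minimizers may be taken with support equal to $\supp\nu$. A sum of $N$ successive functionals of norm at most one has norm at most $\Lambda(N)$. Hence for successive measures $\xi_1,\dots,\xi_N$,
\begin{equation}\label{entropy}
 \Phi\Big(\sum\xi_a\Big)\le\sum\Phi(\xi_a)+\Big\|\sum\xi_a\Big\|_1\log\Lambda(N).
\end{equation}

Choose $k\ge2$ and then $d$ so that
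\[
 \delta:=\frac nk+\frac{\log\Lambda(k^d)}d\le\frac1{4n^2},
\]
and put $R=rk^d$. Divide $[1,R]$ into $k$ equal intervals, divide each of these in the same way, and continue for $d$ steps. For an interval $J$ which is divided into $J_1,\dots,J_k$, consider the difference $|J|\Phi(\nu_J)-\sum_a|J_a|\Phi(\nu_{J_a})$. These differences telescope, and by \eqref{entropy} their sum is at most $R\log\Lambda(k^d)$. The lengths $|J|$ add up to $dR$. So for some $J$, with $\mu=\nu_J$,
\[
 \Phi(\mu)\le\frac1k\sum_a\Phi(\nu_{J_a})+\frac{\log\Lambda(k^d)}d .
\]

Let $w$ be a minimizer for $\Phi_n(\mu)$ and let $w_a$ be its restriction to $\supp\nu_{J_a}$. Any $k$ successive unit vectors $v_a$ satisfy $|\sum v_a|_n\le k+n$, since at most $k+n$ of the vectors $E_iv_a$ are nonzero. Thus $\sum_a|w_a|^*\le k+n$. By concavity of the logarithm,
\[
 \Phi_n(\mu)\ge\frac1k\sum_a\big(\Phi(\nu_{J_a})-\log|w_a|^*\big)
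 \ge\frac1k\sum_a\Phi(\nu_{J_a})-\frac nk\ge\Phi(\mu)-\delta .
\]

Put $v=\mu/w$ on $\supp\mu$. Differentiating at the minimizer gives $w'(v)\le1$ for every $w'\ge0$ in the dual ball of $|\cdot|_n$, so $|v|_n\le1$. Let $v^*$ be a minimizer for $\Phi(\mu)$. Then $\|vv^*\|_1\le1$ and $\sum\mu\log(vv^*/\mu)\ge-\delta$. Jensen's inequality gives $\sum\sqrt{\mu vv^*}\ge e^{-\delta/2}$. Hence $\|\sqrt\mu-\sqrt{vv^*}\|_2^2\le\delta$, and $\|\mu-vv^*\|_1\le2\sqrt\delta\le1/n$.
\end{proof}

The next lemma is a weak form of the estimate for rapidly increasing sequences in \cite{S,GM}. Let $A(N)$ be the supremum of $|\sum v_a|$ over all sequences of at most $N$ successive nonzero vectors such that $|v_a|\le1$ and, for $a\ge2$, $|v_a|_n\le1$ for $n=2^{\max\supp v_{a-1}}$.

\begin{lemma}\label{ris}
$A(N)/N\to0$.
\end{lemma}

\begin{proof}
The function $A$ is subadditive, so $\kappa=\lim A(N)/N$ exists. Let $v=\sum v_a$ be as above and fix $L>2$.

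Suppose $n\ge L$. Let $a$ be the last index such that $a=1$ or $2^{\max\supp v_{a-1}}<n$. Then $\sum_{b<a}|v_b|_n\le\sum_{b<a}\|v_b\|_1\le\Lambda(n)$. Also $|v_a|_n\le\Lambda(n)$, and $|v_b|_n\le1$ for $b>a$. So $|v|_n/\Lambda(n)\le2+N/\Lambda(L)$.

Suppose $2\le n<L$. The conditions on $(v_a)$ survive restriction to an interval. So $\sum_{i\le n}|E_iv|\le\sum_{i\le n}A(N_i)$ with $\sum N_i\le N+L$, and this is at most $\kappa N+o(N)$.

It follows that $\kappa\le\max\{1/\Lambda(L),\kappa/\Lambda(2)\}$ for every $L$. Hence $\kappa=0$.
\end{proof}

Set $\tau(N)=\sup_{N'\ge N}(A(N')/N')^{1/2}\in(0,1]$. Choose an increasing function $\Gamma:\N\to\N$ with $\Gamma(m)\ge2^m$ and $\tau(\Gamma(m))\le m^{-2}$. Starting with $R_0=1$, choose $r_j>R_{j-1}$ so that
\begin{equation}\label{lengths}
 \frac2{r_j}+R_{j-1}\tau(r_j)\le\frac1j,\qquad \tau(r_j)\le\tau(R_{j-1})^4,
\end{equation}
and put $R_j=R(j,r_j)$.

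\begin{defin}
A probability has \emph{order} $j$ if it is the average of $N$ probabilities $\mu_1<\dots<\mu_N$, its \emph{constituents}, where $r_j\le N\le R_j$, every $\mu_a$ is $r_j$-flat, and $\mu_a$ is $\Gamma(\max\supp\mu_{a-1})$-flat for $a\ge2$.
\end{defin}

\begin{lemma}\label{orders}
If $\mu^k$ has order $j_k$ for $k\le K$, there are pairwise disjoint sets $W_j$ with $\mu^k(\N\setminus W_{j_k})\le K/j_k$ for all $k$.
\end{lemma}

\begin{proof}
Let $\mu^k$ have $N_k$ constituents $\mu_a$. For each of them take $v_a,v_a^*$ witnessing the stronger of its flatness conditions. Put
\[
 v^k=N_k^{-1}\sum_av_a,\qquad w^k=\sum_av_a^*,\qquad \tau_k=\tau(N_k).
\]
Then $\|\mu^k-v^kw^k\|_1\le1/r_{j_k}$ and $|v^k|\le\tau_k^2$. Also $w^k(z)\le|z|_{N_k}\le N_k|z|$ for all $z$.

Let $W_j$ be the set of $i$ at which $\max_k\tau_kw^k(i)$ is attained only by indices $k$ with $j_k=j$. Fix $k$ and write $j=j_k$. The complement of $W_j$ is covered by the sets $B_l=\{\tau_kw^k\le\tau_lw^l\}$ with $j_l\ne j$.

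If $j_l<j$, then
\[
 (v^kw^k)(B_l)\le\frac{\tau_l}{\tau_k}\,w^l(v^k)\le R_{j-1}\tau_k .
\]

If $j_l>j$, then $\tau_l\le\tau_k^4$. For the constituents of $\mu^k$ we have $(v_av_a^*)(B_l)\le(\tau_l/\tau_k)|v_a|_{N_l}$. Let $a_0$ be the last index such that $a_0=1$ or $\Gamma(\max\supp\mu_{a_0-1})<N_l$. For $a>a_0$ we have $|v_a|_{N_l}\le1$. For $a<a_0$, the choice of $\Gamma$ gives
\[
 |v_a|_{N_l}\le\max\supp\mu_{a_0-1}\le\tau_l^{-1/2}.
\]
Thus $(v_av_a^*)(B_l)\le\tau_k$ for $a\ne a_0$, and $(v^kw^k)(B_l)\le1/N_k+\tau_k$.

Sum over $l$ and use \eqref{lengths}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sets}]
Take disjoint infinite sets $L_c\subseteq\N$ with $j(c):=\min L_c\ge c$. Let $\D_c$ consist of the rational probabilities of order $j(c)$ whose constituents $\mu_a$ themselves have orders $j_a\in L_c$, with $j_a\ge\max\supp\mu_{a-1}$ for $a\ge2$. Fix such a representation for each member of $\D_c$.

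If $c\ge t$, put $\mu^{[t]}=\mu$. If $c<t$, obtain $\mu^{[t]}$ by retaining only the constituents $\mu_a$ with $a\ge2$ and $\max\supp\mu_{a-1}\ge t$. At most one discarded constituent meets $[t,\infty)$, which gives b).

a) Call a block sequence \emph{rapid} if its $i$th term is $i$-flat and each term after the first is $\Gamma(m)$-flat, where $m$ is the maximum of the preceding support. Subsequences of rapid sequences are rapid. Given an averaging class $\C$, we average three times.

First take $Q_i=R(i,1)$. Lemma \ref{flat} gives a member of $\C$ whose $i$th term is $i$-flat. Pass to a rapid subsequence.

Next write $L_c=\{l_1<l_2<\cdots\}$ and take $Q_i=r_{l_i}+R_{l_i}$. Apply Lemma \ref{flat} to the last $R_{l_i}$ indices of $B_i$. We obtain a member of $\C$ whose $i$th term has order $l_i$ and is $l_i$-flat. Pass to a rapid subsequence in which the order of each term is at least the maximum of the preceding support.

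Finally take $Q_i=2r_{j(c)}$ and average over the second half of $B_i$. These averages belong to $\D_c$.

c) Put $b_0=1$, $K_i=K\max_{c\le b_i}R_{j(c)}$, and choose $b_{i+1}>\max\{b_i,K_i/\delta\}$. Let $t>b_{K+1}$. Given the measures $\mu_k$, there is $0\le i\le K$ such that no $c_k$ lies in $(b_i,b_{i+1}]$.

Keep each $\mu_k$ with $c_k>b_{i+1}$. Replace each $\mu_k$ with $c_k\le b_i$ by the constituents retained in $\mu_k^{[t]}$. The resulting list has at most $K_i$ members, each of order greater than $K_i/\delta$. Apply Lemma \ref{orders} to this list and set $Y_c=\bigcup_{j\in L_c}W_j$.
\end{proof}

\section{Shadows and the space $X$}

Put
\[
 s=2q,\qquad \alpha=\frac1s,\qquad \beta=\frac1{s-1},\qquad \omega_l=2^{(l+1)\alpha-l\beta}\quad(l\ge0).
\]
Note that $s>2$ and $\alpha<\beta<1$. With $C_0$ as in \eqref{ros} and $C_2=s2^{s-1}$, fix $0<\gamma<1/2$ such that
\begin{equation}\label{gamma}
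 2\gamma\sum_{l\ge0}\omega_l\le\frac14,\qquad 10\,C_0C_2\gamma^{1/2}\le1 .
\end{equation}

\begin{defin}
A \emph{triple} $F=(f,\ph,\rho)$ consists of a \emph{functional} $f\in c_{00}$, a \emph{shadow} $\ph\in c_{00}$ with $\ph\ge0$, and a number $\rho\ge0$. Its \emph{cost} is $[F]=\|\ph\|_s^s+\rho$. Triples are added componentwise. For a scalar $\lambda$ and an interval $E$ we put
\[
 \lambda F=(\lambda f,|\lambda|^{1/2}\ph,|\lambda|^q\rho),\qquad
 EF=(Ef,E\ph,\rho+\|\ph-E\ph\|_s^s).
\]
\end{defin}

Thus $[\lambda F]=|\lambda|^q[F]$ and $[EF]=[F]$. Observe that $F+F$ and $2F$ are in general different. Since $(a+b)^s\ge a^s+b^s$, for arbitrary intervals $E_k$ we have
\begin{equation}\label{super}
 \sum[F_k]\le\Big[\sum E_kF_k\Big]\le\Big[\sum F_k\Big],
\end{equation}
with equality if the shadows are disjoint. For pairwise disjoint sets $Y_k$, Minkowski's inequality gives
\begin{equation}\label{near}
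 \Big[\sum F_k\Big]^{1/s}\le\Big(\sum[F_k]\Big)^{1/s}+\sum\|(\N\setminus Y_k)\ph_k\|_s .
\end{equation}
For independent random triples, summing \eqref{ros} over the coordinates gives
\begin{equation}\label{random}
 \Ex\Big[\sum F_k\Big]\le C_0\Big(\Big\|\sum\Ex\ph_k\Big\|_s^s+\sum\Ex[F_k]\Big).
\end{equation}

Let $\mathbb F$ be the countable field generated by the numbers $w^{1/q}$, with $w$ a positive rational. Consider all finite sequences $(h_b,\mu_b)_{b\le j}$, $j\ge0$, where $h_b\in c_{00}$ is $\mathbb F$-valued and $\mu_1<\dots<\mu_j$ are rational probabilities. Fix an injection $\sigma$ from this countable set into $\N$ such that
\[
 \sigma\big((h_b,\mu_b)_{b\le j}\big)>\max\supp\mu_j\qquad(j\ge1).
\]
The values of $\sigma$ are called \emph{codes}.

\begin{defin}\label{atoms}
The class of \emph{atoms} is the smallest class with properties a) and b) below. A \emph{molecule} is a finite formal sum of atoms. A functional $h$ is \emph{controlled} by a probability $\mu$ if there is a random molecule $H=(h',\ph,\rho)$ with
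\[
 \Ex h'=h,\qquad \Ex[H]\le1,\qquad \Ex\ph^s\le\mu .
\]
A sequence $(h_a,\mu_a)_{a\le N}$ in the domain of $\sigma$ is \emph{special} if $N\le\min\supp\mu_1$, each $h_a$ is controlled by $\mu_a$, and $\mu_a\in\D_{c_a}$, where $c_a=\sigma((h_b,\mu_b)_{b<a})$.
\begin{description}
\item[a)] The triples $\lambda E(e_i^*,e_i,0)$ are atoms, called \emph{coordinate atoms}.
\item[b)] Given a special sequence and a nonempty interval $J\subseteq[1,N]$, let
\[
 S(J)=\Big(\gamma|J|^\alpha\sum_{a\in J}h_a,\ \sum_{a\in J}\mu_a^{1/s},\ 0\Big).
\]
The triples $\lambda ES(J)$ are atoms, called \emph{special atoms}.
\end{description}
Here $\lambda$ is any scalar and $E$ is any interval. The space $X$ is the completion of $c_{00}$ under
\[
 \|x\|=\sup\{f(x): F=(f,\ph,\rho)\text{ is a molecule},\ [F]\le1\}.
\]
\end{defin}

Each atom is given together with a representation as above. The atom $\lambda ES(J)$ has cost $|\lambda|^q|J|$. Its \emph{terms} are the functionals $\lambda\gamma|J|^\alpha Eh_a$, $a\in J$. For a molecule $F=\sum F_k$ we write $F|_E=\sum EF_k$. We denote the dual norm by $\|\cdot\|_*$.

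\begin{lemma}\label{basic}
\begin{description}
\item[a)] The unit vectors form a normalized bimonotone basis of $X$. Every molecule satisfies $\|f\|_*\le[F]^{1/q}$ and $\supp f\subseteq\supp\ph$.
\item[b)] If $x_1<\dots<x_n$, then $\|\sum x_i\|^p\ge\sum\|x_i\|^p$.
\end{description}
\end{lemma}

\begin{proof}
We show by induction that $|f|\le[F]^{1/s}\ph$ for all molecules. This holds for coordinate atoms. It is preserved by scalar multiples, restrictions and, by \eqref{super}, sums. If it holds for the values of $H$ in Definition \ref{atoms}, then
\[
 |h|\le(\Ex[H]^{2/s})^{1/2}(\Ex\ph^2)^{1/2}\le\mu^{1/s}.
\]
Since $\alpha=1/s$, it then holds for $S(J)$.

Hence $\|x\|_\infty\le\|x\|\le\|x\|_1$. The rest of a) follows from scaling and from $[F|_E]\le[F]$. For b), take molecules $F_i$ of cost at most one which almost norm $x_i$, restricted to successive intervals. Then $[\sum b_iF_i]\le\sum|b_i|^q$.
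\end{proof}

For a finite family of molecules $F_k=(f_k,\ph_k,\rho_k)$ we use the parameters
\[
 A=\Big\|\sum\ph_k\Big\|_s,\qquad B=\sum[F_k],\qquad M=\sum\|\ph_k\|_s^s .
\]

\begin{lemma}\label{interp}
$\|\sum f_k\|_*\le C_1A^{1-\beta}B^\beta$, where $C_1=3C_0$.
\end{lemma}

\begin{proof}
Both sides are multiplied by $|\lambda|$ when each $F_k$ is replaced by $\lambda F_k$. So we may assume $A=1$. Note that $1-\beta(q-1)=q\beta$.

If $B\ge1$, replace each $F_k$ by $n=\lceil B^\beta\rceil$ copies of $n^{-1}F_k$. The sum has the same functional, and its cost is at most $n^q+n^{1-q}B\le(2^q+1)B^{q\beta}$.

If $B<1$, put $n=B^{-\beta}$. Let $\xi_k$ be independent, equal to $n$ with probability $1/n$ and to $0$ otherwise. By \eqref{random},
\[
 \Big\|\sum f_k\Big\|_*^q\le\Ex\Big[\sum\xi_kF_k\Big]\le C_0(n^{-q}+n^{q-1}B)=2C_0B^{q\beta}.\qedhere
\]
\end{proof}

Restricting an atom to an interval does not lower its cost. The next result shows that it is nevertheless enough for the restricted shadows to be small.

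\begin{prop}\label{small}
For every $\theta>0$ there is $\eta\in(0,1)$ such that $\|\sum f_k\|_*\le\theta$ whenever $A\le1$, $B\le1$ and $M\le\eta$.
\end{prop}

\begin{proof}
Call $\kappa>0$ \emph{good} if there is $D$ such that all finite families of molecules satisfy
\begin{equation}\label{good}
 \Big\|\sum f_k\Big\|_*\le A^{1-\beta}(\kappa B^\beta+DM^\beta).
\end{equation}
By H\"older's inequality, \eqref{good} then applies to the expected functional of a family of random molecules, with $A,B,M$ replaced by their expectations. The number $C_1$ is good, with $D=0$. So it suffices to prove that $\kappa/2$ is good whenever $\kappa$ is.

Breaking molecules into atoms preserves $A$ and does not increase $B$ or $M$, so assume that the $F_k$ are atoms. Choose $l_0$ with $C_1\sum_{l\ge l_0}\omega_l\le\kappa/8$. By Lemma \ref{interp}, the atoms with $[F_k]\le2^{l_0}\|\ph_k\|_s^s$ contribute at most $C_1A^{1-\beta}(2^{l_0}M)^\beta$.

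Any other atom with nonzero functional is special, say $F_k=\lambda ES(J)$. Put $n=|J|$ and let $J'$ be the interval of those $a\in J$ with $\supp\mu_a\subseteq E$. Then $|J'|<2^{-l_0}n$. The functional $f_k$ is the sum of the terms indexed by $J'$, its \emph{interior}, and of at most two \emph{boundary terms}.

Consider the interiors with $2^l\le n/|J'|<2^{l+1}$, so that $l\ge l_0$. Each is $2^{(l+1)\alpha}$ times the functional of an atom $\lambda'S(J')$ with $|\lambda'|\le|\lambda|$. That atom has shadow at most $\ph_k$ and cost at most $2^{-l}[F_k]$. By Lemma \ref{interp} this group contributes at most $C_1\omega_lA^{1-\beta}B^\beta$.

Divide the boundary terms into two families, each containing at most one term of each atom. In one family consider the group with $2^l\le n<2^{l+1}$. Let $H_a$ witness that $h_a$ is controlled by $\mu_a$. The corresponding term is $\gamma2^{(l+1)\alpha}$ times the expected functional of $R_k=\lambda'H_a|_E$, for some $|\lambda'|\le|\lambda|$. The shadow $\chi_k$ of $R_k$ satisfies $\Ex\chi_k^s\le\ph_k^s$, and $\Ex[R_k]\le2^{-l}[F_k]$. Using Minkowski's inequality for the first parameter, we see that the expected parameters of $(R_k)$ are at most $A$, $2^{-l}B$ and $M$. The contribution of this group is therefore bounded by each of
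\[
 \gamma C_1\omega_lA^{1-\beta}B^\beta
 \quad\text{and}\quad
 \gamma A^{1-\beta}\big(\kappa\omega_lB^\beta+2^{(l+1)\alpha}DM^\beta\big).
\]
Use the first bound for $l\ge l_0$ and the second for $l<l_0$.

Adding up, and using \eqref{gamma}, the coefficient of $A^{1-\beta}B^\beta$ is at most $\kappa/8+\kappa/8+\kappa/4$. The coefficient of $A^{1-\beta}M^\beta$ is finite and independent of the family.
\end{proof}

Our second estimate says that it is wasteful to use a special atom for only a few of its terms. It has no multiplicative constant, which is essential for an isometric result.

\begin{prop}\label{subst}
Let $F=F^1+F^0$ be a molecule, where $F^0$ is a sum of special atoms. Select at most four terms from each atom of $F^0$, and let $r$ be the sum of all selected terms. Then
\[
 \|f^1+r\|_*^q\le[F]-\tfrac12[F^0].
\]
\end{prop}

\begin{proof}
For an atom $F_k=\lambda ES(J)$ of $F^0$, with $n=|J|$, put
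\[
 R_k=\xi_k\lambda\gamma n^\alpha\sum_{a\text{ selected}}H_a|_E .
\]
Here $H_a$ witnesses the control of $h_a$, and $\xi_k$ equals $n^\alpha$ with probability $n^{-\alpha}$ and $0$ otherwise. All random choices are independent. Let $\chi_k$ be the shadow of $R_k$. Since $\Ex\xi_k^{1/2}=n^{-\alpha/2}$, and the $H_a$ have disjoint shadows,
\[
 \Ex\chi_k\le\gamma^{1/2}\ph_k,\qquad
 \Ex[R_k]\le4\gamma^qn^{\alpha(2q-1)}|\lambda|^q\le4\gamma^q[F_k].
\]
The random molecule $R=\sum R_k$ has expected functional $r$. By \eqref{random} and \eqref{super}, $\Ex[R]\le5C_0\gamma^q[F^0]$.

For $b,z\ge0$ we have
\[
 b^{s-1}z+z^s\le(b+z)^s-b^s\le C_2(b^{s-1}z+z^s).
\]
Put $P=\sum_i\ph^1(i)^{s-1}\ph^0(i)$. The left inequality gives $[F]\ge[F^1]+P+[F^0]$. The right one and \eqref{gamma} give
\[
 \Ex[F^1+R]\le[F^1]+C_2\big(\gamma^{1/2}P+5C_0\gamma^q[F^0]\big)\le[F^1]+P+\tfrac12[F^0].
\]
Finally, $\|f^1+r\|_*^q\le\Ex[F^1+R]$ by convexity.
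\end{proof}

\section{The asymptotic models of $X$}

\begin{thm}\label{models}
The space $X$ is reflexive. If $(x^1_n),\dots,(x^k_n)$ are weakly null sequences in $X$ and $\U$ is a free ultrafilter on $\N$, then
\begin{equation}\label{formula}
 \lim_{n_1,\U}\cdots\lim_{n_k,\U}\Big\|\sum_{i=1}^kx^i_{n_i}\Big\|^p=\sum_{i=1}^k\lim_{n,\U}\|x^i_n\|^p .
\end{equation}
Every asymptotic model of $X$, and so every spreading model, is isometrically equivalent to the unit vector basis of $\ell_p$.
\end{thm}

We first describe what must happen when two successive vectors fail the upper $\ell_p$ estimate.

\begin{defin}
Let $c=\sigma((h_b,\mu_b)_{b\le j})$ with $j\ge1$. Let $I$ be a finite interval and let $\supp u\subseteq I$.
\begin{description}
\item[a)] $c$ is \emph{$\eta$-active on $I$} if $j\le\max I$ and $\sum_{b\le j}\mu_b(I)\ge\eta$.
\item[b)] $c$ is \emph{neutral for $(u,I)$} if $\max\supp\mu_j=\max I$ and $h_{b+1}(u)=-h_b(u)$ for all $b<j$.
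\end{description}
\end{defin}

A code which is $\eta$-active on $I$ exceeds $\min I$. It is $\eta$-active on at most $(\max I)/\eta$ members of any family of disjoint intervals. Neutral codes will be needed in Section 6.

\begin{lemma}\label{reduction}
For each $\ep>0$ there are $\theta,\eta\in(0,1)$, and for each finite interval $I$ with $\min I\ge1/\eta$ there is $K(I)\in\N$, with the following property. Let $t>\max I$. Let $u,y\in c_{00}$ have norm at most one, with $u$ supported in $I$ and $y$ beyond $t$. Suppose that
\[
 \|u+y\|>(\|u\|\oplus\|y\|)+\ep .
\]
Then there are a molecule $G=(g,\psi,\rho)$ and at most $K(I)$ probabilities $\nu_k\in\D_{c_k}$ such that
\begin{description}
\item[a)] $[G]\le1$ and $g(y)>\theta$;
\item[b)] $\psi\le\sum_k(\nu_k^{[t]})^{1/s}$;
\item[c)] every $c_k$ is $\eta$-active on $I$ and is not neutral for $(u,I)$.
\end{description}
\end{lemma}

\begin{proof}
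Choose $\theta$ so that
\begin{equation}\label{theta}
 5\theta+2(8q\theta/\ep)^{1/q}<\ep ,
\end{equation}
and take $\eta$ from Proposition \ref{small}. Write $m=\max I$. Choose $\delta>0$ with $C_1(m^2\delta^{1-\alpha}/\eta)^\beta\le\theta$, and put $K(I)=\lceil m/\delta\rceil$.

Let $x=u+y$, so that $\ep<\|x\|\le2$. Take a molecule $F=\sum F_k$, written as a sum of atoms, with $[F]\le1$ and $f(x)\ge\|x\|-\theta$. We distribute its atoms among a left, a right and a middle molecule, $F=F'+F''+F^0$.

\smallskip
\emph{Step 1. Reduction to boundedly many atoms.}
Coordinate atoms go to the left if their coordinate is at most $m$, and to the right otherwise.

Call a special atom $F_k=\lambda ES(J)$ \emph{light} if $\sum_{a\in J}\mu_a(E\cap I)<\eta$, and \emph{heavy} otherwise. Light atoms go to the right. They satisfy $\|I\ph_k\|_s^s\le\eta[F_k]$. So Proposition \ref{small}, applied to their restrictions to $I$, gives
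\begin{equation}\label{right}
 |f''(u)|\le\theta .
\end{equation}
No further atoms will go to the right.

The special sequence of a heavy atom has length at most $m$. Hence such an atom satisfies $[F_k]\le(m/\eta)\|I\ph_k\|_s^s$. If also $[F_k]<\delta$, then $\ph_k(i)^s\le\delta^{1-\alpha}\ph_k(i)$. Since $\sum_k\ph_k(i)\le1$ for every $i$, the costs of the heavy atoms with $[F_k]<\delta$ add up to at most $m^2\delta^{1-\alpha}/\eta$. By Lemma \ref{interp}, the sum of their functionals has norm at most $\theta$. Put them on the left.

\smallskip
\emph{Step 2. The remaining atoms.}
At most $1/\delta$ atoms remain. For each of them let $a_0\in J$ be the first index with
\[
 \sum_{a\in J,\ a\le a_0}\mu_a(E\cap I)\ge\eta .
\]
All codes $c_a$ with $a\in J$, $a>a_0$ are $\eta$-active on $I$. There are three cases, and in each we define an index $a_*$.

\emph{Case 1.} Some $a_*\in J$ with $a_*>a_0$ has $c_{a_*}$ neutral for $(u,I)$. Put the atom in the middle. The terms with $a<a_*$ vanish on $y$. Those among them with $\supp\mu_a\subseteq E$ are consecutive, and their values on $u$ cancel in pairs. Select the unpaired one, if there is one. Select also the at most two terms with $a<a_*$ for which $E$ meets but does not contain $\supp\mu_a$, and the term $a_*$. The terms with $a>a_*$ vanish on $u$. Their codes are not neutral, because $\mu_{a_*}$ lies beyond $m+1$.

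\emph{Case 2.} Case 1 does not apply, and $\max\supp\mu_{a_0}\le m$. Put the atom on the left and let $a_*=a_0$. Only the terms with $a>a_*$ act on $y$.

\emph{Case 3.} Case 1 does not apply, and $\max\supp\mu_{a_0}>m$. Put the atom in the middle, let $a_*=a_0$, and select the term $a_0$. Later terms vanish on $u$. Earlier terms vanish on $y$, and they act on $u$ as the restriction of the atom to $I\cap[1,\min\supp\mu_{a_0})$. By the choice of $a_0$ and Proposition \ref{small}, these restrictions, summed over all atoms in Case 3, give a functional of norm at most $\theta$.

In each case call the restriction of the atom to $[t,\infty)\cap(\max\supp\mu_{a_*},\infty)$ its \emph{remainder}. Only codes satisfying c) occur in the nonzero terms of a remainder, or contribute to its shadow.

\smallskip
\emph{Step 3. Some sum of remainders is large on $y$.}
Suppose that every subfamily of the remainders has total action at most $2\theta$ on $y$, in absolute value. Let $r$ be the sum of the selected terms. Steps 1 and 2 then give
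\[
 |f'(y)|\le3\theta,\qquad |f^0(x)-r(x)|\le3\theta .
\]
By Proposition \ref{subst},
\[
 \|x\|-4\theta\le(f'+f''+r)(x)\le\|x\|\big(1-\tfrac12[F^0]\big)^{1/q}\le\|x\|\Big(1-\frac{[F^0]}{2q}\Big).
\]
Hence $[F^0]\le8q\theta/\ep$. Since $[F']+[F'']\le1$, H\"older's inequality gives $f'(u)+f''(y)\le\|u\|\oplus\|y\|$. Together with \eqref{right} this yields
\[
 \|x\|\le(\|u\|\oplus\|y\|)+5\theta+2(8q\theta/\ep)^{1/q},
\]
contrary to \eqref{theta} and the hypothesis. So, after a change of sign if necessary, some sum of remainders has action greater than $2\theta$ on $y$.

\smallskip
\emph{Step 4. Passing to tails.}
Consider one of these remainders $\lambda ES(J)$, with nonzero shadow; now $E\subseteq[t,\infty)$. Let $a\in J$ be the first index for which $\supp\mu_a$ meets $E$. All later indices $b$ have $c_b>t$, so $\mu_b^{[t]}=\mu_b$.

Remove from $E$ the points up to $\max\supp(\mu_a-\mu_a^{[t]})$, removing nothing if this difference is zero. By Proposition \ref{sets} b), the part of the shadow that is removed has $s$th power of its $\ell_s$ norm at most $|\lambda|^q/c_a\le\eta|\lambda|^q$. By Proposition \ref{small}, these removals together change the action on $y$ by at most $\theta$.

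Let $G$ be the sum of what is left. Then a) holds by \eqref{super}. Each atom has $|\lambda|\le1$ and at most $m$ terms, which gives b) and c).
\end{proof}

\begin{prop}\label{array}
Let $I_1<I_2<\cdots$ be finite intervals and let $\ep>0$. There are $N,t\in\N$ with the following property. If $u_1,\dots,u_N,y\in c_{00}$ have norm at most one, $\supp u_m\subseteq I_m$, and $y$ lies beyond $t$, then for some $m\le N$,
\[
 \|u_m+y\|\le(\|u_m\|\oplus\|y\|)+\ep .
\]
\end{prop}

\begin{proof}
Take $\theta,\eta$ from Lemma \ref{reduction}. Discarding finitely many intervals, assume $\min I_1\ge1/\eta$. Choose $L$ with $L\theta>4L^{1/q}$. Put $N_0=0$ and choose
\[
 N_l>N_{l-1}+\sum_{m\le N_{l-1}}K(I_m)\,\frac{\max I_m}\eta\qquad(1\le l\le L).
\]
Let $N=N_L$ and $K=\sum_{m\le N}K(I_m)$. Take $t>\max I_N$ as in Proposition \ref{sets} c), with $\delta=K^{-s}$.

Suppose the conclusion fails. For every $m\le N$, Lemma \ref{reduction} provides a molecule $G_m$ and a set $Z_m$ of at most $K(I_m)$ codes, all $\eta$-active on $I_m$. By the choice of $N_l$ we can successively pick $m_l\in(N_{l-1},N_l]$ so that no code in $Z_{m_1}\cup\dots\cup Z_{m_{l-1}}$ is $\eta$-active on $I_{m_l}$. The sets $Z_{m_l}$ are then pairwise disjoint.

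Apply Proposition \ref{sets} c) to the probabilities attached to the $G_{m_l}$. Then apply \eqref{near} with the sets $\bigcup_{c\in Z_{m_l}}Y_c$. We get
\[
 \Big[\sum_lG_{m_l}\Big]^{1/s}\le L^{1/s}+K\delta^{1/s}\le2L^{1/s}.
\]
Therefore $L\theta<\sum_lg_{m_l}(y)\le4L^{1/q}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{models}]
We first prove \eqref{formula} for bounded coordinatewise null sequences. Let $(u_m)$ and $(y_n)$ be two such sequences, which we may take in the unit ball. Put
\[
 d_m=\lim_{n,\U}\big(\|u_m+y_n\|-(\|u_m\|\oplus\|y_n\|)\big).
\]
By Lemma \ref{basic} b), $d_m\ge0$. We claim that $d_m\to0$. Otherwise, after passing to a subsequence and truncating, we may assume that the $u_m$ are supported in successive intervals and that $d_m>\ep$ for all $m$. Take $N,t$ from Proposition \ref{array}. For $\U$-almost all $n$, a suitable finitely supported truncation of $y_n$ beyond $t$ violates its conclusion. This proves the claim.

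It follows that
\[
 \lim_{n_k,\U}\Big\|\sum_{i\le k}x^i_{n_i}\Big\|^p-\Big\|\sum_{i<k}x^i_{n_i}\Big\|^p\longrightarrow\lim_{n,\U}\|x^k_n\|^p
 \quad\text{as }\min_{i<k}n_i\to\infty .
\]
Induction on $k$ gives \eqref{formula}.

In particular, no functional can be bounded below by a positive constant on a bounded block sequence, since that sequence has sums of $k$ terms with norm $O(k^{1/p})$. So the basis is shrinking. It is boundedly complete by Lemma \ref{basic} b). Hence $X$ is reflexive, and all normalized basic sequences in $X$ are weakly null. The last assertion now follows from \eqref{formula}.
\end{proof}

\section{Operators, and the failure of unconditionality}

\begin{thm}\label{ops}
\begin{description}
\item[a)] Let $Y,Z$ be subspaces of $X$ and let $Q:X\to X/Z$ be the quotient map. Every operator $T:Y\to X/Z$ differs from a scalar multiple of $Q|_Y$ by a compact operator.
\item[b)] Every operator on a quotient of a subspace of $X$ is a multiple of the identity plus a compact operator. Every infinite-dimensional quotient of a subspace of $X$ is hereditarily indecomposable.
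\item[c)] For every basic sequence $(y_k)$ in $X$ and every $N$ there is a block sequence $y^1,\dots,y^N$ of $(y_k)_{k\ge N}$ with
\[
 \Big\|\sum_{a=1}^Ny^a\Big\|\ge\frac\gamma{40}\,N^{1/(2q)}\Big\|\sum_{a=1}^N(-1)^ay^a\Big\| .
\]
So no basic sequence in $X$ is unconditional or asymptotically unconditional.
\end{description}
\end{thm}

The upper estimates which we need come from a second application of Lemma \ref{reduction}. A vector which is almost normed with one code is hardly detected by the other codes.

\begin{lemma}\label{step}
For each $\ep>0$ there are $\ep'>0$ and $t_0\in\N$ with the following property. Let $I$ be a finite interval with $\min I\ge t_0$, let $\supp u\subseteq I$ and $\|u\|\le1$, and let $c$ be neutral for $(u,I)$. Then there is $t>\max I$ such that
\[
 \|u+y\|\le(\|u\|\oplus\|y\|)+\ep
\]
whenever $y\in c_{00}$ and $\mu\in\D_c$ lie beyond $t$, $\|y\|\le1$, and some molecule $D=(d,\chi,\rho)$ satisfies
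\[
 [D]\le1,\qquad \chi^s\le4\mu,\qquad d(y)\ge\|y\|-\ep' .
\]
\end{lemma}

\begin{proof}
Take $\theta,\eta$ from Lemma \ref{reduction}. Choose $\lambda\in(0,1)$ with $\lambda^{q-1}<\theta/4$, and put $\ep'=\lambda\theta/2$. There is $\zeta>0$ with
\[
 \big((1+\lambda^q)^{1/s}+2\zeta\big)^2\le1+\ep' .
\]
Let $t_0\ge\max\{1/\eta,8\zeta^{-s}\}$. Given $I$, choose $0<\delta\le1/t_0$ with $K(I)\delta^{1/s}\le\zeta$. Take $t>\max I$ from Proposition \ref{sets} c) for $K(I)+1$ and $\delta$.

If the inequality fails, Lemma \ref{reduction} gives $G=(g,\psi,\rho')$ and probabilities $\nu_k$ whose codes differ from $c$. Apply Proposition \ref{sets} c) to $\mu$ and the $\nu_k$. Then $\|Y_c\psi\|_s\le\zeta$. Since $c>t_0$, we also have $\mu(\N\setminus Y_c)\le1/c+\delta\le2/t_0$, so $\|(\N\setminus Y_c)\chi\|_s\le\zeta$. By \eqref{near}, $\|d+\lambda g\|_*\le1+\ep'$. But then
\[
 \|y\|+\ep'=\|y\|-\ep'+\lambda\theta<(d+\lambda g)(y)\le\|y\|+\ep' ,
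\]
which is impossible.
\end{proof}

\begin{prop}\label{dependent}
Let $I_1<I_2<\cdots$ be finite intervals. Let $x_k$ and $h_k$ have rational coordinates and be supported in $I_k$, with
\[
 \|x_k\|\to1,\qquad \|h_k\|_*<\tfrac12,\qquad h_k(x_k)=v\quad\text{for all }k.
\]
For a probability $w$ put $x(w)=\sum_kw(k)^{1/p}x_k$ and $h(w)=\sum_kw(k)^{1/q}h_k$. Let $\epsilon_a=1$ if $v=0$, and $\epsilon_a=(-1)^a$ otherwise. Then for every $N$ there are probabilities $w^1<\dots<w^N$ such that
\[
 \Big\|\sum_{a=1}^N\epsilon_ax(w^a)\Big\|\le4N^{1/p},\qquad
 \Big\|\sum_{a=1}^Nh(w^a)\Big\|_*\le\gamma^{-1}N^{1/(2q)} .
\]
\end{prop}

\begin{proof}
Choose molecules $D_k=(d_k,\chi_k,\rho_k)$ of cost at most one, restricted to $I_k$, with $d_k(x_k)\to1$.

The functionals of all molecules of cost at most one, restricted to $I_k$, form a symmetric norming set for the span of $(e_i)_{i\in I_k}$. Their convex hull therefore contains the open dual ball of that finite-dimensional space. Hence $h_k$ is the expected functional of a random molecule $H_k$ of cost at most $1/2$, whose shadow $\ph_k$ is supported in $I_k$. Choose a rational probability $\mu_k$ with support $I_k$ such that
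\[
 \mu_k\ge\Ex\ph_k^s+\tfrac14\chi_k^s .
\]

For a rational probability $w$ put $\mu(w)=\sum w(k)\mu_k$ and $D(w)=\sum w(k)^{1/q}D_k$. The random molecule $\sum w(k)^{1/q}H_k$ shows that $h(w)$ is controlled by $\mu(w)$. The functional $h(w)$ is $\mathbb F$-valued and $h(w)(x(w))=v$. Also $[D(w)]\le1$, and the $s$th power of the shadow of $D(w)$ is at most $4\mu(w)$. The value of $D(w)$ on $x(w)$ is $\sum w(k)d_k(x_k)$, which tends to one as $\min\supp w\to\infty$.

Let $\C$ be the class of sequences $(\mu(w_j))_j$, where $w_1<w_2<\cdots$ are rational probabilities and $\|x(w_j)\|\to1$. It contains $(\mu_k)$. Since $x(w_J)=|J|^{-1/p}\sum_{j\in J}x(w_j)$, Theorem \ref{models} shows that $\C$ is an averaging class. By Proposition \ref{sets} a), for all $c$, $t$ and $\ep'>0$ there is a rational probability $w$ such that
\begin{equation}\label{choice}
 \mu(w)\in\D_c\text{ lies beyond }t,\qquad \|x(w)\|\le2,\qquad d(w)(x(w))\ge\|x(w)\|-\ep' ,
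\end{equation}
where $d(w)$ is the functional of $D(w)$.

Take $\ep'$ and $t_0$ from Lemma \ref{step} for $\ep=1/(2N)$. We choose $w^a$ recursively by \eqref{choice}, with
\[
 c=c_a=\sigma\big((h(w^b),\mu(w^b))_{b<a}\big),
\]
so that the vectors $u_a=(4N^{1/p})^{-1}\sum_{b\le a}\epsilon_bx(w^b)$ satisfy
\begin{equation}\label{partial}
 \|u_a\|\le\frac12\Big(\frac aN\Big)^{1/p}+\frac a{2N}\le1 .
\end{equation}
For $a=1$ take $t=\max\{t_0,N\}$. Suppose that $w^1,\dots,w^a$ have been chosen, with $a<N$. Let $I=[\min\supp\mu(w^1),\max\supp\mu(w^a)]$. Since $h(w^b)(u_a)=\epsilon_bv/(4N^{1/p})$, the code $c_{a+1}$ is neutral for $(u_a,I)$. Take $t$ from Lemma \ref{step} and then $w^{a+1}$ from \eqref{choice}. The lemma, applied to $y=u_{a+1}-u_a$ and $D=\epsilon_{a+1}D(w^{a+1})$, gives \eqref{partial} for $a+1$.

The case $a=N$ of \eqref{partial} is the first estimate. The sequence $(h(w^a),\mu(w^a))_{a\le N}$ is special, so $\gamma N^\alpha\|\sum h(w^a)\|_*\le N^{1/q}$. This is the second.
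\end{proof}

\begin{proof}[Proof of Theorem \ref{ops}]
a) Identify $(X/Z)^*$ with $Z^\perp$. We first show that for weakly null sequences $(y_k)\subseteq Y$ and $(f_k)\subseteq Z^\perp$,
\begin{equation}\label{implication}
 f_k(y_k)\to0\quad\text{implies}\quad f_k(Ty_k)\to0 .
\end{equation}
If not, by scaling and passing to a subsequence we may assume that $\|y_k\|=1$, $\|f_k\|_*\le1/4$, $f_k(Ty_k)\ge\delta>0$ and $\sum_{j\ne k}|f_j(Ty_k)|\le1$.

Passing to a further subsequence, we find rational $x_k,h_k$ as in Proposition \ref{dependent}, with $v=0$, such that $\sum\|y_k-x_k\|\le1$ and $\sum\|f_k-h_k\|_*\le1$. To obtain $h_k(x_k)=0$ exactly, correct a truncation of $f_k$ by a small multiple of a functional norming $x_k$. Then approximate it inside the rational hyperplane $\{h:h(x_k)=0\}$.

With $w^1,\dots,w^N$ from that proposition, put
\[
 y=\sum_{a,k}w^a(k)^{1/p}y_k\in Y,\qquad f=\sum_{a,k}w^a(k)^{1/q}f_k\in Z^\perp .
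\]
Then
\[
 N\delta-1\le f(Ty)\le\|T\|\,(4N^{1/p}+1)(\gamma^{-1}N^{1/(2q)}+1).
\]
This is false for large $N$, which proves \eqref{implication}.

Let $U$ and $V$ be the vector spaces of weakly null sequences in $Y$ and in $Z^\perp$. Fix a free ultrafilter $\U$. Define linear maps $A,B$ from $U$ into the algebraic dual of $V$ by
\[
 (A\mathbf y)(\mathbf f)=\lim_\U f_k(y_k),\qquad (B\mathbf y)(\mathbf f)=\lim_\U f_k(Ty_k).
\]
Applying \eqref{implication} along subsequences, we see that $B\mathbf y$ vanishes on the kernel of $A\mathbf y$. Hence $B\mathbf y$ is a multiple of $A\mathbf y$. So $B=WA$, where $W$ is a linear map on the range of $A$ for which every nonzero vector is an eigenvector. It follows that $B=\lambda A$ for some scalar $\lambda$.

Suppose that $T_0=T-\lambda Q|_Y$ is not compact. By reflexivity there is a weakly null sequence $(y_k)$ in $Y$ with $\inf\|T_0y_k\|>0$. Take norm one functionals $f_k\in Z^\perp$ norming $T_0y_k$. We may assume that $f_k\to f$ weakly. Then $\liminf(f_k-f)(T_0y_k)>0$, contrary to $B=\lambda A$.

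b) Let $Z\subseteq Y$ and let $T$ be an operator on $Y/Z\subseteq X/Z$. By a), $(T-\lambda\,\mathrm{Id})Q|_Y$ is compact for some $\lambda$. Since $Q|_Y$ is a quotient map onto $Y/Z$, the operator $T-\lambda\,\mathrm{Id}$ is compact. A projection of this form has finite-dimensional range or kernel. Subspaces of $Y/Z$ are again quotients of subspaces of $X$, so the second assertion follows.

c) Normalize $(y_k)$; it is then weakly null. Pass to a subsequence of $(y_k)_{k\ge N}$ for which there are rational vectors $x_k$, supported in successive intervals, with $\sum\|y_k-x_k\|\le\gamma/8$. Choose rational $h_k$ on the same intervals with $h_k(x_k)=1/4$ and $\|h_k\|_*<1/2$.

Take $w^1,\dots,w^N$ from Proposition \ref{dependent}, and put $y^a=\sum_kw^a(k)^{1/p}y_k$. The functional $\sum h(w^a)$ takes the value $N/4$ on $\sum x(w^a)$. Hence
\[
 \Big\|\sum_ay^a\Big\|\ge\frac\gamma8N^{1-1/(2q)},\qquad
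 \Big\|\sum_a(-1)^ay^a\Big\|\le5N^{1/p}.
\]
Since $1-1/(2q)-1/p=1/(2q)$, this completes the proof.
\end{proof}

\begin{remark}
The range of $p$ cannot be enlarged. By \cite[Theorem A]{OS2}, a space with a basis whose block spreading models are all isometrically $\ell_1$ contains $\ell_1$, and the same holds for $c_0$. So an isometrically unique $\ell_p$ or $c_0$ asymptotic model forces the existence of an unconditional basic sequence exactly in these two cases.
\end{remark}

Our estimates do not determine the local structure of $X$, and we leave the following open.

\begin{problem}
Is there a uniformly convex space satisfying Theorems \ref{models} and \ref{ops}?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AD} S. A. Argyros and I. Deliyanni: \emph{Examples of asymptotic $\ell_1$ Banach spaces}, Trans. Amer. Math. Soc., \textbf{349} (1997), 973--995.

\bibitem{AGMM} S. A. Argyros, A. Georgiou, A. Manoussakis and P. Motakis: \emph{The complete separation of the two finer asymptotic $\ell_p$ structures for $1\le p<\infty$}, arXiv:2106.12323.

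\bibitem{AGM} S. A. Argyros, A. Georgiou and P. Motakis: \emph{Non-asymptotic $\ell_1$ spaces with unique $\ell_1$ asymptotic model}, arXiv:1910.02335.

\bibitem{AH} S. A. Argyros and R. G. Haydon: \emph{A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem}, Acta Math., \textbf{206} (2011), 1--54.

\bibitem{AM} S. A. Argyros and P. Motakis: \emph{On the complete separation of asymptotic structures in Banach spaces}, Adv. Math., \textbf{362} (2020); arXiv:1902.10092.

\bibitem{DM} I. Deliyanni and A. Manoussakis: \emph{Asymptotic $\ell_p$ hereditarily indecomposable Banach spaces}, Illinois J. Math., \textbf{51} (2007), 767--803.

\bibitem{F} V. Ferenczi: \emph{Quotient hereditarily indecomposable Banach spaces}, Canad. J. Math., \textbf{51} (1999), 566--584.

\bibitem{GM} W. T. Gowers and B. Maurey: \emph{The unconditional basic sequence problem}, J. Amer. Math. Soc., \textbf{6} (1993), 851--874.

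\bibitem{HO} L. Halbeisen and E. Odell: \emph{On asymptotic models in Banach spaces}, Israel J. Math., \textbf{139} (2004), 253--291.

\bibitem{K} C. Krause: \emph{Some partial results on the $\ell_p$ spreading model problem}, Amer. Math. Soc. meeting abstract 1131-46-206 (2017).

\bibitem{Ma} B. Maurey: \emph{A remark about distortion}, Oper. Theory Adv. Appl., \textbf{77} (1995), 131--142.

\bibitem{MMT} B. Maurey, V. D. Milman and N. Tomczak-Jaegermann: \emph{Asymptotic infinite-dimensional theory of Banach spaces}, Oper. Theory Adv. Appl., \textbf{77} (1995), 149--175.

\bibitem{MR} B. Maurey and H. P. Rosenthal: \emph{Normalized weakly null sequence with no unconditional subsequence}, Studia Math., \textbf{61} (1977), 77--98.

\bibitem{OS1} E. Odell and Th. Schlumprecht: \emph{The distortion problem}, Acta Math., \textbf{173} (1994), 259--281.

\bibitem{OS2} E. Odell and Th. Schlumprecht: \emph{A problem on spreading models}, J. Funct. Anal., \textbf{153} (1998), 249--261.

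\bibitem{OTW} E. Odell, N. Tomczak-Jaegermann and R. Wagner: \emph{Proximity to $\ell_1$ and distortion in asymptotic $\ell_1$ spaces}, J. Funct. Anal., \textbf{150} (1997), 101--145.

\bibitem{R} H. P. Rosenthal: \emph{On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables}, Israel J. Math., \textbf{8} (1970), 273--303.

\bibitem{S} Th. Schlumprecht: \emph{An arbitrarily distortable Banach space}, Israel J. Math., \textbf{76} (1991), 81--95.

\bibitem{Ts} B. S. Tsirelson: \emph{Not every Banach space contains $\ell_p$ or $c_0$}, Funct. Anal. Appl., \textbf{8} (1974), 138--141.

\end{thebibliography}
\end{document}
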